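\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\SL}{SL} \DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL} \DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PO}{PO} \DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU} \DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End} \DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Comm}{Comm} \DeclareMathOperator{\dist}{dist}
\newcommand{\Gam}{\Gamma} \newcommand{\gam}{\gamma}
\newcommand{\Lam}{\Lambda} \newcommand{\lam}{\lambda}
\newcommand{\Del}{\Delta} \newcommand{\om}{\omega}
\newcommand{\bs}{\backslash} \newcommand{\wt}{\widetilde}
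\newcommand{\R}{\mathbb{R}} \newcommand{\C}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bfG}{\mathbf{G}} \newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfI}{\mathbf{I}} \newcommand{\bfJ}{\mathbf{J}}
\newcommand{\bfV}{\mathbf{V}}
\newcommand{\calE}{\mathcal{E}} \newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}} \newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\fk}{\mathfrak}

\title[Arithmeticity and non-elementary subgroups]{Arithmeticity, superrigidity and non-elementary subgroups of rank one Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gam$ be a lattice in a simple Lie group $G$ of real rank one. We prove that $\Gam$ is arithmetic as soon as the non-dense orbits of some non-elementary subgroup of $G$ form a dense subset of $\Gam\bs G$. For connected simple subgroups this is the theorem of Bader, Fisher, Miller, and Stover on totally geodesic submanifolds, and for lattices it is the commensurator criterion of Margulis. Here the subgroup may be as small as a Schottky group. The main step is a superrigidity theorem that needs no compatibility hypothesis on the target and applies to every subgroup with non-amenable closure. As applications, we show that geodesically rich representations into simple groups extend, which answers a question of Baldi, Miller, Stover, and Ullmo for such targets, and that every Zariski dense subgroup of a nonarithmetic lattice has discrete commensurator.
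\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In all that follows, $G$ is a connected adjoint simple Lie group of real rank one, for example $\PU(n,1)$ with $n\ge1$ or $\PO_0(n,1)$ with $n\ge2$, and $\Gam<G$ is a lattice. A subgroup of $G$ is \emph{non-elementary} if it contains two loxodromic elements with no common fixed point at infinity, or equivalently if its closure is not amenable. For $\Lam<G$, let $\calE(\Lam)$ be the set of points of $\Gam\bs G$ whose $\Lam$-orbit is not dense. Our main result is the following.

\begin{thm}[Arithmeticity]\label{thm:main}
Let $\Lam<G$ be any non-elementary subgroup. If $\calE(\Lam)$ is dense in $\Gam\bs G$, then $\Gam$ is arithmetic.
\end{thm}

Two extreme cases are known. When $\Lam$ is connected and simple, this is the dynamical form of the theorem of Bader, Fisher, Miller, and Stover that a finite volume real \cite{BFMS1} or complex \cite[Thm.~1.1]{BFMS2} hyperbolic manifold with infinitely many maximal totally geodesic submanifolds of dimension at least two is arithmetic. Parts of that theorem were also obtained by Margulis--Mohammadi \cite{MM} and Baldi--Ullmo \cite{BU}. When $\Lam$ is a lattice, Theorem~\ref{thm:main} amounts to the commensurator criterion of Margulis \cite[Ch.~IX]{Margulis}. Theorem~\ref{thm:main} also covers discrete groups of infinite covolume, down to Schottky groups of arbitrarily small critical exponent, and it applies to hyperbolic surfaces. We show in \S\ref{ssec:final} that it has a converse and that the hypothesis on $\Lam$ cannot be dropped.

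The results of \cite{BFMS1,BFMS2} have since been strengthened in other directions. For complex submanifolds of nonarithmetic ball quotients, Baldi and Urbanik gave an algorithm listing the maximal ones in the Deligne--Mostow examples \cite{BUr}, and Hu and Zhang bounded their number linearly in the volume \cite{HZ}. Filip, Fisher, and Lowe treated hypersurfaces in negatively curved analytic manifolds \cite{FFL}, and Miller treated convex cocompact manifolds with Fuchsian ends \cite{Miller}. All of this work is about totally geodesic submanifolds that are properly immersed. Our results neither contain it nor follow from it.

To state Theorem~\ref{thm:main} geometrically, let $X$ be the symmetric space of $G$, let $\Gam$ be torsion-free, and put $M=\Gam\bs X$. By a \emph{geodesic submanifold} we mean a properly immersed totally geodesic submanifold $Z\ne M$ of finite volume and dimension at least two. Two immersions of finite covers of a manifold $\Sigma$ are \emph{commensurable} if they agree on a common finite cover of $\Sigma$.

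\begin{cor}[Finiteness]\label{cor:main}
Suppose that $M$ is nonarithmetic.
\begin{enumerate}
\item $M$ has only finitely many maximal geodesic submanifolds.
\item Let $\Sigma$ be a complete locally symmetric manifold of negative curvature, of finite or infinite volume, whose fundamental group is Zariski dense in the connected isometry group of its universal cover. Up to commensurability, only finitely many totally geodesic isometric immersions of finite covers of $\Sigma$ into $M$ have image contained in no geodesic submanifold.
\end{enumerate}
\end{cor}

Part (1) is the theorem of \cite{BFMS1,BFMS2}. In part (2) one can take $\Sigma$ to be a pair of pants with three funnels.

\medskip

Theorem~\ref{thm:main} is deduced from the following result.

\begin{thm}[Superrigidity]\label{thm:SR}
Let $W<G$ be a non-elementary subgroup, $k$ a local field of characteristic zero, $\bfH$ a connected adjoint $k$-simple group, and $\rho:\Gam\to\bfH(k)$ a homomorphism with unbounded, Zariski dense image. Let $V$ be a finite-dimensional representation of $\bfH$ without nonzero fixed vectors. If $\Gam\bs(G\times\bbP(V))$ carries a $W$-invariant probability measure projecting to Haar measure on $\Gam\bs G$, then $\rho$ extends to a continuous homomorphism $G\to\bfH(k)$.
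\end{thm}

In \cite[Thm.~1.6]{BFMS1} and \cite[Thm.~1.3]{BFMS2}, the group $W$ is connected and simple, and the target must either satisfy a condition called \emph{compatibility} or be $G=\PU(n,1)$ itself. Forms of compatibility are also assumed in \cite{BMSU,Miller}. Theorem~\ref{thm:SR} allows every simple target in characteristic zero, and Theorem~\ref{thm:SRgen} treats semisimple ones. This includes $\PGL_{n+1}(\C)$, which \cite{BFMS2} had to avoid by means of nonabelian Hodge theory. The hypothesis on $W$ is optimal: if its closure is amenable, the invariant measure exists for every $\rho$. The theorem also applies to lattices in $\SU(n,1)$, since $\rho$ is trivial on central elements.

We now describe the proof. Its frame is that of \cite{BFMS1,BFMS2}: one lifts invariant measures to a projective bundle and studies the limit using the algebraic representations of Bader and Furman \cite{BF22}. These come with homomorphisms $\tau$ from subgroups of $G$ to subquotients of $\bfH$, and compatibility is an assumption on which $\tau$ can exist. We show instead that if $\rho$ does not extend, then the $\tau$ that actually occur are trivial on the geodesic flow (Proposition~\ref{prop:key}). The reason is that the graph of $\rho$ is then Zariski dense in a product $G\times H$. A nontrivial $\tau$ would confine the cross ratios of the limit set of this graph to a subgroup that is too small. To pass from superrigidity to arithmeticity we use the work of Benoist and Quint \cite{BQ} in place of Ratner's theorems, and we twist the projective bundle in order to handle finite orbits.

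Several ideas in the proof of Proposition~\ref{prop:key} come from elsewhere. Transport around quadrilaterals of stable and unstable leaves goes back to Brin \cite{Brin}. That cross ratios of a Zariski dense group generate a large subgroup is the idea behind theorems of Benoist \cite{Benoist} and Guivarc'h--Raugi \cite{GR}. Zariski density of the graph was used to prove rigidity by Dal'Bo--Kim \cite{DK} and Kim--Oh \cite{KO}.

\medskip

We give two applications. Baldi, Miller, Stover, and Ullmo call a representation as in the next statement \emph{geodesically rich}. They ask whether such representations extend, and prove this under a compatibility or a cohomological rigidity hypothesis \cite[\S1.2]{BMSU}.

\begin{thm}[Rich representations]\label{thm:rich}
Let $k$, $\bfH$, and $\rho$ be as in Theorem~\ref{thm:SR}. Suppose that $M$ contains infinitely many distinct maximal geodesic submanifolds $Z_i$ such that $\rho(\Gam_i)$ is not Zariski dense, where $\Gam_i<\Gam$ is the stabilizer of a lift of $Z_i$. Then $\rho$ extends.
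\end{thm}

\begin{rem}
A superrigidity theorem for rich representations into further target groups was announced in a seminar at Yale in February 2026, to the best of our knowledge by A.~Maldague. We have not seen its statement. It may overlap with Theorem~\ref{thm:rich} and with the case of connected $W$ in Theorem~\ref{thm:SR}.
\end{rem}

Greenberg and Shalom asked whether a discrete Zariski dense subgroup with dense commensurator must be an arithmetic lattice; see \cite{BFMvL}. Known cases include groups whose limit set is not the whole boundary \cite{Mj} and normal subgroups of lattices \cite{KM,FMvL}. We settle the question for all subgroups of nonarithmetic lattices in $G$.

\begin{thm}[Commensurators]\label{thm:comm}
Suppose that $\Gam$ is nonarithmetic and $\Lam<G$ is Zariski dense. Then $\calE(\Lam)$ is finite. If $\Lam\le\Gam$, then $\Gam\cap\Comm_G(\Lam)$ has finite index in $\Comm_G(\Lam)$, and so $\Comm_G(\Lam)$ is discrete.
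\end{thm}

The paper is organized as follows. Section~\ref{sec:prelim} fixes notation and recalls algebraic representations. In \S\ref{sec:SR} we deduce Theorem~\ref{thm:SR} from Proposition~\ref{prop:key}, which is proved in \S\ref{sec:key}. Theorem~\ref{thm:main} is proved in \S\ref{sec:main}. The applications and some final comments are in \S\ref{sec:final}.

\section{Preliminaries on $G$}\label{sec:prelim}

\subsection{Subgroups of $G$}\label{ssec:subgroups}

We regard $G$ as the identity component of $\bfG(\R)$ for a connected adjoint $\R$-simple group $\bfG$, and the Zariski topology on $G$ is that of $\bfG$. Lie algebras are denoted by Gothic letters.

Let $B$ be the boundary of $X$, with its Lebesgue measure class. Fix a geodesic with endpoints $\xi^\pm\in B$, and write $g^\pm=g\xi^\pm$ for $g\in G$. Let $A$ be the group of transvections along this geodesic and $D_G$ its centralizer, which is the product of $A$ with a compact group. The stabilizer of $\xi^\pm$ is $D_GU^\pm$, where $U^\pm$ is its unipotent radical. The group $A$ grades $\fk g=\bigoplus_{|j|\le2}\fk g_j$, with $\fk u^\pm=\bigoplus_{\pm j>0}\fk g_j$. Every loxodromic element lies in a conjugate of $D_G$.

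We use the following standard facts. The Zariski closure of a non-elementary group has trivial unipotent radical and compact connected center, since the group preserves no point or pair of points of $B$. As $G$ has rank one, the identity component of this closure is therefore $SC_0$, where $S$ is connected, noncompact, and simple, and $C_0$ lies in the centralizer $C$ of $S$. The group $C$ is compact.

Any such $S$ acts transitively on the convex hull $X_S$ of its limit set. This is a totally geodesic subspace, on which $S$ induces the connected isometry group. The normalizer of $S$ preserves $X_S$, and $C$ is its pointwise stabilizer. Every totally geodesic subspace of dimension at least two has the form $X_S$, and there are finitely many up to the action of $G$.

\subsection{Ergodicity}

By Moore's theorem, every unbounded subgroup of $G$ acts ergodically on $\Gam\bs G$. We also use that if $\phi$ is a measurable map from $G$ to a separable metric space, then $g\mapsto\phi(gr)$ converges to $\phi$ locally in measure as $r\to1$. The following is a form of Mautner's lemma.

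\begin{lemma}\label{lem:mautner}
Let $U$ be $U^+$ or $U^-$, and let $a\in D_G$ be loxodromic. For $u\in U$ let $\delta_u$ be a measurable function on $\Gam\bs G$. Suppose that $\delta_u\to0$ in measure as $u\to1$, and that $\delta_{a^{-1}ua}(xa)=\delta_u(x)$ almost everywhere for each $u$. Then $\delta_u=0$ almost everywhere for each $u$.
\end{lemma}

\begin{proof}
The functions $\delta_{a^{-j}ua^j}$ all have the same distribution, and $a^{-j}ua^j\to1$ either as $j\to\infty$ or as $j\to-\infty$.
\end{proof}

\subsection{Algebraic representations}\label{ssec:AR}

From here to the end of \S\ref{sec:key}, $k$ is a local field of characteristic zero, $\bfH$ is a connected adjoint semisimple $k$-group, and $\rho:\Gam\to\bfH(k)$ has Zariski dense image. The group $\bfH$ is the product of its $k$-simple factors. We say that $\rho$ \emph{extends} or \emph{is bounded} on a factor if its projection to that factor has this property.

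Let $T<G$. Suppose that $\bfV$ is a $k$-variety with a left action of $\bfH$ and a commuting right action of a linear algebraic $k$-group $\bfI$, and that $\tau:T\to\bfI(k)$ is a continuous homomorphism. A measurable map $\phi:G\to\bfV(k)$ is a \emph{$T$-algebraic representation} if
\[
\phi(\gam gt)=\rho(\gam)\phi(g)\tau(t)
\]
almost everywhere, for all $\gam\in\Gam$ and $t\in T$. Closed subgroups carry their Lie topology, except that the group called $W$ is always given the discrete topology.

\begin{thm}[{\cite[Thms.~4.3, 4.6]{BF22}; see also \cite[\S4.2]{BFMS2}}]\label{thm:gate}
Let $T<G$ be closed and noncompact. There are a $k$-subgroup $\bfJ\le\bfH$ and an $N_G(T)$-algebraic representation $\Psi:G\to(\bfH/\bfJ)(k)$, with $\bfI=N_\bfH(\bfJ)/\bfJ$, such that every $T$-algebraic representation agrees almost everywhere with $\pi\circ\Psi$ for some $\bfH$-equivariant $k$-morphism $\pi$.
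\end{thm}

The map $\Psi$ is called the \emph{$T$-gate}.

\section{The proof of Theorem~\ref{thm:SR}}\label{sec:SR}

In this section we assume the following proposition, whose proof is in \S\ref{sec:key}.

\begin{prop}\label{prop:key}
Suppose that $\rho$ extends on no simple factor of $\bfH$. Then every $A$-algebraic representation is $A$-invariant.
\end{prop}

\begin{thm}\label{thm:hull}
Suppose that $\rho$ extends on no simple factor of $\bfH$, and let $W<G$ be non-elementary. Then every $W$-algebraic representation is essentially constant.
\end{thm}

\begin{proof}
The choice of $A$ was arbitrary, so Proposition~\ref{prop:key} holds for all its conjugates. Applying it to the $T$-gate gives the following.
\begin{itemize}
\item[$(*)$] If a closed noncompact subgroup $T$ is normalized by a conjugate $A'$ of $A$, then every $T$-algebraic representation is $A'$-invariant.
\end{itemize}

Let $\phi$ be a $W$-algebraic representation, and let $R$ be the closed subgroup of all $r\in G$ such that $\phi(gr)=\phi(g)$ almost everywhere. Choose loxodromic elements $a,a'\in W$ with no common fixed point. We may assume that $a\in D_G$. By $(*)$ for $T=\langle a\rangle$ and $T=\langle a'\rangle$, the group $R$ contains $A$ and the transvections along the axis of $a'$. Thus $\fk r$ is a graded subalgebra of $\fk g$, and it does not lie in $\fk g_0+\fk u^-$ because those transvections do not fix $\xi^-$. Hence $\fk r$ contains a nonzero $v\in\fk g_j$ for some $j>0$.

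Let $Z$ be the center of $U^+$. The group $T=\exp(\R v)$ is normalized by $zAz^{-1}$ for every $z\in Z$, and $\phi$ is a $T$-algebraic representation with trivial $\tau$. By $(*)$, $\fk r$ contains $\Ad(z)\fk a$ for all $z\in Z$, so it contains $[\fk z,\fk a]=\fk z$. We can now take $T=Z$, which is normalized by $uAu^{-1}$ for every $u\in U^+$, and conclude in the same way that $\fk r\supseteq[\fk u^+,\fk a]=\fk u^+$. By symmetry $\fk r\supseteq\fk u^-$. Therefore $R=G$.
\end{proof}

For finite orbits we need a twisted form of Theorem~\ref{thm:SR}. Let $V$ be a finite-dimensional representation of $\bfH$ over $k$, and let $\theta:W\to\GL(V)$ be a homomorphism whose image commutes with $\bfH$. Write $\mathcal B(V,\theta)$ for the bundle $\Gam\bs(G\times\bbP(V))$ with the right $W$-action
\[
(g,[v])\cdot w=(gw,[\theta(w)^{-1}v]).
\]
Let $\bfH_0$ be the product of the simple factors on which $\rho$ is unbounded and does not extend.

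\begin{thm}\label{thm:SRgen}
Let $W<G$ be non-elementary. If $\mathcal B(V,\theta)$ carries a $W$-invariant probability measure projecting to Haar measure, then $\bfH_0$ fixes a nonzero vector of $V$.
\end{thm}

Theorem~\ref{thm:SR} is the case in which $\bfH$ is simple and $\theta$ is trivial.

\begin{proof}
Write $\bfH=\bfH_e\times\bfH'$, where $\bfH_e$ is the product of the factors on which $\rho$ extends, and let $\hat\rho:G\to\bfH_e(k)$ be the extension. The change of variables $(g,[v])\mapsto(g,[\hat\rho(g)^{-1}v])$ replaces $\bfH$ by $\bfH'$ and $\theta(w)$ by $\hat\rho(w)\theta(w)$. We may therefore assume that $\rho$ extends on no factor. We may also assume that $W$ is countable. Disintegrating the invariant measure gives probability measures $\nu_g$ on $\bbP(V)$ with
\[
\nu_{\gam gw}=\rho(\gam)\theta(w)^{-1}\nu_g
\]
almost everywhere.

Let $d$ be the least dimension of a subspace $E\subseteq V$ with $\nu_g(\bbP(E))>0$. Distinct subspaces of this dimension meet in a null set, so among them the largest mass is attained by finitely many, say $E_1(g),\dots,E_r(g)$. By ergodicity, $d$ and $r$ are essentially constant. The product of the Pl\"ucker vectors of the $E_i(g)$ is a $W$-algebraic representation with values in $\bbP(\Sym^r\bigwedge^dV)$. By Theorem~\ref{thm:hull} and unique factorization, the set $\{E_i(g)\}$ is essentially independent of $g$. It is then invariant under $\rho(\Gam)$ and $\theta(W)$. As $\rho(\Gam)$ is Zariski dense and $\bfH$ is connected, $\bfH$ preserves $E=E_1$. Replace $W$ by the finite index subgroup preserving $E$, and replace $\nu_g$ by its normalized restriction to $\bbP(E)$. Now $\nu_g$ gives zero mass to every proper subspace of $\bbP(E)$.

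Let $\bfH_E$ be the product of the factors acting nontrivially on $E$, and let $\bfI$ be the Zariski closure of the image of $\theta(W)$ in $\PGL(E)$. These groups commute and $\bfH_E$ is adjoint, so $\bfH_E\times\bfI$ is an algebraic subgroup of $\PGL(E)$. Its group of $k$-points acts on probability measures on $\bbP(E)$ with locally closed orbits, and the stabilizer of $\nu_g$ is compact by Furstenberg's lemma; see \cite[\S3.2]{Zimmer} for both facts. By ergodicity, almost all $\nu_g$ lie in one orbit. Projecting to the first factor gives a $W$-invariant, $\Gam$-equivariant measurable map
\[
\phi:G\to\bfH_E(k)/K
\]
with $K$ compact. The target has an invariant metric. Apply Lemma~\ref{lem:mautner} to $\delta_u(\Gam g)=\dist(\phi(g),\phi(gu))$ and a loxodromic element of $W$, which we may take to lie in $D_G$. It shows that $\phi$ is invariant under $U^\pm$, hence essentially constant. So $\rho$ is bounded on every factor of $\bfH_E$, which means that $\bfH_0$ acts trivially on $E$.
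\end{proof}

\section{The proof of Proposition~\ref{prop:key}}\label{sec:key}

It suffices to treat the $A$-gate $\Psi:G\to\bfV(k)$, where $\bfV=\bfH/\bfJ$. By Theorem~\ref{thm:gate}, it is equivariant for a continuous homomorphism $\tau:D_G\to\bfI(k)$. If $k$ is nonarchimedean, then $\tau(A)$ is trivial because $A$ is connected, and we are done. We thus assume that $k$ is $\R$ or $\C$, and we regard $\bfH(k)$, $\bfI(k)$, and $\bfV(k)$ as real algebraic groups and varieties.

After a change on a null set, $\Psi$ is defined on a conull union of cosets $gD_G$ and satisfies $\Psi(gp)=\Psi(g)\tau(p)$ there for all $p\in D_G$. We will use only the equivariance of $\Psi$, so we are free to replace $\Gam$ by a subgroup of finite index.

\subsection{The graph of $\rho$}

\begin{lemma}\label{lem:graph}
The identity component of the real Zariski closure of $\{(\gam,\rho(\gam)):\gam\in\Gam\}$ is $G\times H$ for a connected semisimple Lie subgroup $H\le\bfH(k)$.
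\end{lemma}

\begin{proof}
Let $\fk l$ be the Lie algebra of the closure. It surjects onto $\fk g$ by Borel density. Its image $\fk l_j$ in a $k$-simple factor $\fk h_j$ of $\fk h$ is nonzero and is normalized by $\rho(\Gam)$. If $k=\R$, then $\fk l_j=\fk h_j$. If $k=\C$, then $\fk l_j+i\fk l_j$ and $\fk l_j\cap i\fk l_j$ are ideals, so $\fk l_j$ is $\fk h_j$ or a real form of it. Thus $\fk l$ is a subdirect product of simple real Lie algebras. It is therefore semisimple, and exactly one of its simple ideals, say $\fk g'$, has nonzero image in $\fk g$.

Suppose that $\fk g'$ has nonzero image in some $\fk h_j$. We obtain an isomorphism $\iota:\fk g\to\fk l_j$ with $\iota\circ\Ad(\gam)=\Ad(\rho(\gam))\circ\iota$ for all $\gam\in\Gam$. Since $\fk l_j$ spans $\fk h_j$ over $k$ and the groups are adjoint, $\iota$ integrates to an extension of $\rho$ on this factor. This is excluded, so $\fk g'=\fk g\times\{0\}$.
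\end{proof}

Passing to finite index, we identify $\Gam$ with a Zariski dense subgroup of $\wt G=G\times H$. Choose opposite minimal parabolic subgroups $D_HU_H^\pm$ of $H$. The common Levi subgroup $D_H$ is the product of a compact group and a vector group. Put
\[
D=D_G\times D_H,\qquad N^\pm=U^\pm\times U_H^\pm .
\]
Let $\calF$ be the variety of minimal parabolic subgroups of $\wt G$. For $\om\in\wt G$ write $\om^\pm=\om DN^\pm\om^{-1}\in\calF$. The map $n\mapsto(\om n)^-$ identifies $N^+$ with the Zariski open set of points opposite to $\om^+$, and similarly with the signs reversed.

A Zariski dense homomorphism from $\Gam$ to a noncompact connected simple Lie group admits an equivariant measurable map from $B$ to the variety of minimal parabolic subgroups, and this map takes almost every pair of points to an opposite pair \cite[Thms.~2.5, 3.4]{BF14}. Apply this to each noncompact simple factor of $H$ and use the identity map on the factor $G$. We obtain a $\Gam$-equivariant measurable map
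\[
f:B\to\calF
\]
whose first coordinate is the identity, such that $f(\xi)$ and $f(\eta)$ are opposite for almost every $(\xi,\eta)$. Let $\calL\subseteq\calF$ be its essential image. This set is closed and $\Gam$-invariant, hence Zariski dense.

\subsection{Analytic functions on the limit set}

Lemmas of the following kind are familiar; compare \cite{Benoist,ELO}.

\begin{lemma}\label{lem:analytic}
There is a Zariski dense subset $\calL_0\subseteq\calL$ such that a germ of a real analytic function at a point of $\calL_0$ that vanishes on $\calL$ is zero.
\end{lemma}

\begin{proof}
A Zariski dense subgroup of a semisimple group contains an $\R$-regular element \cite{BL,Prasad}. That is, some $\gam\in\Gam$ equals $\om d\om^{-1}$, where $d\in D$ acts on $\fk n^-$ as a product $ms$ of commuting maps, with $m$ in a compact group and $s$ diagonalizable with eigenvalues in $(0,1)$. In the chart $v\mapsto(\om\exp v)^+$, which identifies $\fk n^-$ with a Zariski open subset of $\calF$, the element $\gam$ acts by $ms$. The set $\calL$ meets this chart in a Zariski dense subset $\calL'$, so it contains the origin $\om^+$.

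Let $F\neq0$ be an analytic germ at the origin that vanishes on $\calL'$. In coordinates diagonalizing $s$, group the Taylor series as $F=\sum_\kappa F_\kappa$ with $F_\kappa(sv)=\kappa F_\kappa(v)$. Each $F_\kappa$ is a polynomial, and the numbers $\kappa\in(0,1]$ accumulate only at $0$. Let $\kappa$ be the largest with $F_\kappa\ne0$. By dominated convergence, $\kappa^{-j}F(s^jv)\to F_\kappa(v)$ locally uniformly on $\fk n^-$. Choose $j_i\to\infty$ with $m^{j_i}\to1$. For $v\in\calL'$ we have $F(s^{j}m^{j}v)=0$ for large $j$, and so $F_\kappa(v)=0$. This contradicts the Zariski density of $\calL'$. We can therefore take $\calL_0=\Gam\om^+$.
\end{proof}

\subsection{Invariance under holonomy}

If $f(\xi)$ and $f(\eta)$ are opposite, let
\[
\Omega(\xi,\eta)=\{\om\in\wt G:\ \om^+=f(\xi),\ \om^-=f(\eta)\},
\]
which is a single coset $\om D$. For $\om=(g,h)$ put
\[
\Phi(\om)=h^{-1}\Psi(g)\in\bfV(k).
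\]
This is defined on all of $\Omega(\xi,\eta)$ for almost every $(\xi,\eta)$. Let $D$ act on $\bfV(k)$ on the right by $v\cdot(p,z)=z^{-1}v\tau(p)$. Then
\begin{equation}\label{eq:Phi}
\Phi(\gam\om d)=\Phi(\om)\cdot d\qquad(\gam\in\Gam,\ d\in D).
\end{equation}

\begin{lemma}\label{lem:holonomy}
For almost every $(\xi,\eta,\eta')$, if $\om\in\Omega(\xi,\eta)$ and $\om'\in\Omega(\xi,\eta')\cap\om N^+$, then $\Phi(\om)=\Phi(\om')$. For almost every $(\xi,\xi',\eta)$, the same holds if $\om\in\Omega(\xi,\eta)$ and $\om'\in\Omega(\xi',\eta)\cap\om N^-$.
\end{lemma}

\begin{proof}
By symmetry we prove only the first statement. Choose measurably
\[
\om(g)=(g,h(g))\in\Omega(g^+,g^-)
\]
for almost every $g\in G$, and put $y(g)=\Phi(\om(g))$. Let $I$ be the real Zariski closure of $\tau(A)$, which is abelian. The orbits of $D_H\times I$ on $\bfV(k)$ are locally closed \cite[\S3.1]{Zimmer}. By \eqref{eq:Phi}, the orbit of $y(g)$ does not change when $g$ is multiplied by $\Gam$ on the left or by $A$ on the right. By ergodicity, $y$ takes values almost everywhere in a single orbit. The group $D_H\times I$ is the product of a compact group and an abelian group. It thus has a bi-invariant metric, which descends to an invariant metric on this orbit.

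For $u\in U^+$, let $\om(g,u)$ be the unique point of $\om(g)N^+$ that lies in $\Omega(g^+,(gu)^-)$. Its first coordinate is $gu$, and
\[
\om(g,u)=\om(gu)\,(1,\zeta(g,u)),
\]
where $\zeta(g,u)$ is the $D_H$-component of $h(gu)^{-1}h(g)\in D_HU_H^+$. Define
\[
\delta_u(g)=\dist\bigl(\Phi(\om(g)),\Phi(\om(g,u))\bigr).
\]
Replacing $\om(g)$ by $\gam\om(g)(a,z)$, with $\gam\in\Gam$, $a\in A$, and $z\in D_H$, replaces $\om(g,u)$ by $\gam\om(g,u)(a,z)$, whose first coordinate is $\gam ga\cdot a^{-1}ua$. By \eqref{eq:Phi} and invariance of the metric, $\delta_u$ is independent of the choice of $h$, descends to $\Gam\bs G$, and satisfies $\delta_{a^{-1}ua}(ga)=\delta_u(g)$. Moreover,
\[
\delta_u(g)\le\dist(y(g),y(gu))+\dist(1,\zeta(g,u)),
\]
and both terms tend to zero locally in measure as $u\to1$. Lemma~\ref{lem:mautner} gives $\delta_u=0$ almost everywhere, for each $u$.

The map $(g,u)\mapsto(g^+,g^-,(gu)^-)$ is a submersion onto a conull subset of $B^3$. By Fubini's theorem, for almost every triple the assertion holds for one pair $(\om,\om')$. By \eqref{eq:Phi} it then holds for all such pairs.
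\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

Let $\calU\subseteq N^+\times N^-$ be the Zariski open set of pairs $(n,n')$ that admit a factorization
\begin{equation}\label{eq:cross}
n'^{-1}n=n_1\,c(n,n')\,n_2^{-1},\qquad n_1\in N^+,\ c(n,n')\in D,\ n_2\in N^-.
\end{equation}
This factorization is unique, and the \emph{cross ratio} $c:\calU\to D$ is a regular map. Fix a generic pair $(\xi,\eta)$ and a point $\om\in\Omega(\xi,\eta)$. Let $D'\le D$ be the stabilizer of $\Phi(\om)$, which is a closed subgroup. We must show that $A\times\{1\}\le D'$, since this says that $\Psi(ga)=\Psi(g)$ for $a\in A$ and $\om=(g,h)$.

We identify $\calU$ with a Zariski open subset of $\calF\times\calF$ by
\[
(n,n')\mapsto((\om n)^-,(\om n')^+).
\]
For almost every $(\eta',\xi')$, the pair $(f(\eta'),f(\xi'))$ corresponds to a point $(n,n')\in\calU$. Then $\om n\in\Omega(\xi,\eta')$ and $\om n'\in\Omega(\xi',\eta)$. By \eqref{eq:cross},
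\[
\om nn_2=\om n'n_1\,c(n,n'),
\]
so both $\om nn_2$ and $\om n'n_1$ lie in $\Omega(\xi',\eta')$. Four applications of Lemma~\ref{lem:holonomy} give
\[
\Phi(\om nn_2)=\Phi(\om n)=\Phi(\om)=\Phi(\om n')=\Phi(\om n'n_1).
\]
By \eqref{eq:Phi}, it follows that $c(n,n')\in D'$. Since $c$ is continuous and $D'$ is closed, $c$ maps all of $\calU\cap(\calL\times\calL)$ into $D'$.

Choose a point of $\calU\cap(\calL_0\times\calL_0)$. Near its image, the closed subgroup $D'$ is the zero set of finitely many real analytic functions. Their compositions with $c$ vanish on $\calL\times\calL$. By Lemma~\ref{lem:analytic}, applied in each variable in turn, they vanish on a neighborhood of the chosen point. Hence $c$ maps a nonempty open set into $D'$, and on that set the $\fk d$-valued form $c^{-1}dc$ takes values in $\fk d'$. This form has rational coefficients on the affine space $N^+\times N^-$. It therefore takes values in $\fk d'$ on all of $\calU$.

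Finally, take a homomorphism $\SL_2(\R)\to G\times\{1\}$ that sends the upper and lower unipotent subgroups into $U^+$ and $U^-$ and the positive diagonal subgroup onto $A$. For $|st|<1$ we have
\[
c\left(\begin{pmatrix}1&s\\0&1\end{pmatrix},\begin{pmatrix}1&0\\t&1\end{pmatrix}\right)=\begin{pmatrix}(1-st)^{-1}&0\\0&1-st\end{pmatrix}.
\]
Differentiating shows that $\fk a\subseteq\fk d'$. Thus $A\times\{1\}\le D'$, as required. \qed

\section{The proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Orbit closures}\label{ssec:BQ}

Let $S\le G$ be a connected noncompact simple subgroup with centralizer $C$.

\begin{lemma}\label{lem:saturate}
Let $\Lam\le SC$ be non-elementary, and let $Y\ne\Gam\bs G$ be a closed $\Lam$-invariant set. Then $YC$ is a closed null set.
\end{lemma}

\begin{proof}
Let $C_\epsilon$ be the closed $\epsilon$-ball about $1$ for a bi-invariant metric on $C$. It is normalized by $SC$, so $YC_\epsilon$ is closed and $\Lam$-invariant. By ergodicity, $YC_\epsilon$ is either null or all of $\Gam\bs G$. Since $\bigcap_\epsilon YC_\epsilon=Y$, it is null for small $\epsilon$. Finitely many of its translates cover the closed set $YC$.
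\end{proof}

Now let $\Lam$ be a finitely generated Zariski dense subgroup of $S$. Its closure is either discrete or $S$, so is compactly generated, and its centralizer is $C$. Let $\calS$ be the set of closed $\Lam$-invariant sets $Y\subseteq\Gam\bs G$ on which the stabilizer of $Y$ in $G$ acts transitively and preserves a $\Lam$-ergodic probability measure. We give $\calS$ the topology of weak convergence of these measures. The Zariski closure of $\Ad(\Lam)$ is connected and semisimple without compact factors, so the following applies.

\begin{thm}[{Benoist--Quint \cite[\S\S1.1--1.3]{BQ}}]\label{thm:BQ}
\leavevmode
\begin{enumerate}
\item The closure of every $\Lam$-orbit belongs to $\calS$.
\item The members of $\calS$ that meet a given compact subset of $\Gam\bs G$ form a compact set.
\item If $Y_i\to Y$ in $\calS$, then there are $c_i\in C$ with $Y_i\subseteq Yc_i$ for all large $i$.
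\end{enumerate}
\end{thm}

In our situation $\calS$ is itself compact. Indeed, choose a $\Gam$-invariant family of disjoint horoballs in $X$ with cocompact complement. Fix $o\in X_S$, and let $r$ bound the displacement of $o$ by a finite generating set of $\Lam$. If an orbit $g\Lam o$ stayed at depth greater than $r$ in these horoballs, it would lie in a single one. This is impossible, since its limit set has more than one point. So one compact set meets every $\Lam$-orbit in $\Gam\bs G$, and (2) applies.

\subsection{Setup for the proof of Theorem~\ref{thm:main}}

Let $\ell\subset\R$ be the field generated by the traces of $\Ad(\Gam)$. It is finitely generated, and by \cite{Vinberg} we may take $\bfG$ to be defined over $\ell$ with $\Gam<\bfG(\ell)$. An embedding $\sigma$ of $\ell$ in a local field $k$ gives a $k$-group $\bfH=\bfG\times_\sigma k$ and a homomorphism $\rho:\bfG(\ell)\to\bfH(k)$, and $\rho(\Gam)$ is Zariski dense. The next lemma is the usual last step in the arithmeticity theorem of Margulis.

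\begin{lemma}\label{lem:place}
If $\Gam$ is nonarithmetic, then $\sigma$ can be chosen so that $\rho|_\Gam$ is unbounded and does not extend on some simple factor. In other words, $\bfH_0\neq\{1\}$.
\end{lemma}

\begin{proof}
First let $\bfG$ be absolutely simple. If $\rho|_\Gam$ extends, then $k$ is archimedean and the differential of the extension identifies $\fk g\otimes_\R k$ with $\fk h$. Then $\sigma$ fixes every trace, so it is the inclusion. If the lemma fails, $\rho(\Gam)$ is therefore bounded for every other $\sigma$. A transcendental trace could be sent to an arbitrarily large complex number, so $\ell$ is a number field. Since $\Gam$ is bounded at all places of $\ell$ other than the given one, it is arithmetic; see \cite[Cor.~12.2.8]{DM}.

The only other case is $G\cong\PSL_2(\C)$. Here the traces of $\Gam$ on the complex Lie algebra $\fk{sl}_2(\C)$ generate a number field $\ell'$. By \cite[Thm.~8.3.2]{MR}, $\Gam$ is unbounded at a place of $\ell'$ other than the given one, and the corresponding representation does not extend, for the same reason as above. Extend this place to the compositum of $\ell'$ and its complex conjugate, which contains $\ell$. This exhibits the representation as a simple factor of $\rho|_\Gam$.
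\end{proof}

The next lemma is the lifting construction of \cite[\S8.2]{BFMS2}. It applies to any $k$, $\bfH$, and $\rho$ as in \S\ref{ssec:AR}.

\begin{lemma}\label{lem:lift}
Let $W$ be non-elementary, and let $Y_i=\Gam g_iL_i$ be closed finite volume orbits of closed subgroups $L_i\ge W$ whose probability measures converge to Haar measure. Put $\Del_i=\Gam\cap g_iL_ig_i^{-1}$. Then the Zariski closure of $\rho(\Del_i)$ contains $\bfH_0$ for all large $i$.
\end{lemma}

\begin{proof}
Otherwise we may assume that it contains $\bfH_0$ for no $i$. Let $V$ be the $\bfH$-invariant complement to the $\bfH_0$-fixed vectors in the exterior algebra $\bigwedge^*\fk h$. We claim that $\rho(\Del_i)$ preserves a probability measure $m_i$ on $\bbP(V)$.

Let $\fk j$ be the Lie algebra of the Zariski closure of $\rho(\Del_i)$. If $\bfH_0$ does not normalize $\fk j$, then the line $\bigwedge^{\dim\fk j}\fk j$ projects to a line in $V$ that $\rho(\Del_i)$ preserves. If $\bfH_0$ normalizes $\fk j$, choose a simple ideal $\fk h_1\subseteq\fk h_0$ not contained in $\fk j$. Then $[\fk j,\fk h_1]\subseteq\fk j\cap\fk h_1=0$, so $\rho(\Del_i)$ acts on $\fk h_1\subseteq V$ through a finite group. This proves the claim.

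The product of Haar measure on $g_iL_i$ with $m_i$ descends to a probability measure on $\Del_i\bs(g_iL_i\times\bbP(V))$. Its image in $\mathcal B(V,1)$ is $W$-invariant and projects to the measure of $Y_i$. The fibers are compact, so a subsequence of these measures converges to a $W$-invariant probability measure projecting to Haar measure. As $V$ has no nonzero $\bfH_0$-fixed vector, this contradicts Theorem~\ref{thm:SRgen}.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}

\begin{prop}\label{prop:finite}
Suppose that $\Gam$ is nonarithmetic and that $\Lam$ is a finitely generated Zariski dense subgroup of $S$. Then there are finitely many $Y_1,\dots,Y_m\in\calS$, all different from $\Gam\bs G$, such that
\[
\calE(\Lam)=Y_1C\cup\dots\cup Y_mC.
\]
\end{prop}

\begin{proof}
It suffices to show that $\Gam\bs G$ is an isolated point of $\calS$. Indeed, the other members of $\calS$ then form a compact set. By Theorem~\ref{thm:BQ}(3), each such $Y$ has a neighborhood whose members all lie in $YC$. A finite subcover and Theorem~\ref{thm:BQ}(1) give one inclusion, and Lemma~\ref{lem:saturate} gives the other.

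Suppose then that $Y_i\to\Gam\bs G$ with $Y_i\ne\Gam\bs G$. Write $Y_i=\Gam g_iL_i$, where $L_i$ is the stabilizer of $Y_i$ if $Y_i$ is infinite, and $L_i=\Lam$ if $Y_i$ is finite. In the first case $0\ne\fk l_i\ne\fk g$, so $L_i$ is not Zariski dense in $G$, as it normalizes $\fk l_i$. Choose $\sigma$ as in Lemma~\ref{lem:place}.

\smallskip
\emph{Case 1: $S\ne G$.} Then no $L_i$ is Zariski dense. The Zariski closure of $\Del_i=\Gam\cap g_iL_ig_i^{-1}$ is a proper $\ell$-subgroup of $\bfG$. Let $\fk j$ be its Lie algebra over $\ell$. The intersection $\bigcap_{\gam\in\Gam}\Ad(\gam)\fk j$ is a proper ideal of a simple Lie algebra, hence is zero. This remains true after extending scalars by $\sigma$, so $\fk j\otimes_\sigma k$ contains no nonzero ideal of $\fk h$. Thus the Zariski closure of $\rho(\Del_i)$ does not contain $\bfH_0$, contradicting Lemma~\ref{lem:lift}.

\smallskip
\emph{Case 2: $S=G$.} Then every $Y_i$ is finite. After conjugating $\Lam$ and translating the $Y_i$, we may assume that $\Lam\cap\Gam$ has finite index in $\Lam$. Suppose that $\Gam g$ has finite $\Lam$-orbit. Then conjugation by $g$ maps the Zariski dense subgroup $\Lam\cap\Gam\cap g^{-1}\Gam g$ of $\bfG(\ell)$ into $\bfG(\ell)$. This automorphism is therefore defined over $\ell$, and $g\in\bfG(\ell)$ because $\bfG$ is adjoint. So $\rho(g)$ is defined whenever $\Gam g\in Y_i$, and also whenever $g\in\Lam$.

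Let $V=\End(\fk h_0)$. Let $\bfH$ act on $V$ by $h\cdot v=\Ad(h)\circ v$, and put $\theta(\lam)v=v\circ\Ad(\rho(\lam))^{-1}$ for $\lam\in\Lam$. These two actions commute. The formula
\[
\Gam g\longmapsto\Gam\bigl(g,[\Ad(\rho(g))|_{\fk h_0}]\bigr)
\]
defines a $\Lam$-equivariant section of $\mathcal B(V,\theta)$ over $Y_i$. Push forward the uniform measure on $Y_i$ by this section and pass to a convergent subsequence. The limit is a $\Lam$-invariant probability measure projecting to Haar measure. Since $\bfH_0$ fixes no nonzero vector of $V$, this contradicts Theorem~\ref{thm:SRgen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\Gam$ is nonarithmetic. Shrinking $\Lam$ can only enlarge $\calE(\Lam)$. We may therefore assume that $\Lam$ is finitely generated and lies in the identity component $SC_0$ of its Zariski closure, as in \S\ref{ssec:subgroups}. The group $\Lam_S=S\cap\Lam C$ is an extension of the image of $\Lam$ in $S/(S\cap C)$ by the finite group $S\cap C$. It is thus finitely generated and Zariski dense in $S$.

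Let $x\in\calE(\Lam)$, and let $Y$ be the closure of $x\Lam$. By Lemma~\ref{lem:saturate}, $YC$ is a closed null set, and it is invariant under $\Lam C=\Lam_SC$. Hence $x\in\calE(\Lam_S)$. By Proposition~\ref{prop:finite} and Lemma~\ref{lem:saturate}, $\calE(\Lam_S)$ is a closed null set. So $\calE(\Lam)$ is not dense.
\end{proof}

\section{Other results and final comments}\label{sec:final}

\subsection{The proofs of Corollary~\ref{cor:main} and Theorem~\ref{thm:comm}}

We keep the notation of \S\ref{ssec:BQ}.

\begin{lemma}\label{lem:types}
Let $Y=\Gam gL\in\calS$ be different from $\Gam\bs G$, where $L$ is its stabilizer. Then one of the following holds.
\begin{enumerate}
\item[(a)] The identity component of $L$ lies in $C$, and $YC$ is a finite union of $C$-orbits.
\item[(b)] There is a connected simple subgroup $S'\ne G$ with $S\le S'\le L\le N_G(S')$, and $gX_{S'}$ covers a geodesic submanifold $Z_Y$ of $M$. If $\Gam g'\in YC$, then the image of $g'X_S$ lies in $Z_Y$.
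\end{enumerate}
\end{lemma}

\begin{proof}
The Zariski closure of $L$ contains $S$. Its identity component is therefore $S'C_0'$ as in \S\ref{ssec:subgroups}, with $S\le S'$, and $\fk l$ is an ideal in its Lie algebra. Suppose that $\fk l\supseteq\fk s'$. Then $L$ acts transitively on $X_{S'}\supseteq X_S$ with compact stabilizers. As $Y$ is closed and has finite volume, (b) follows. Otherwise $\fk l$ commutes with $\fk s'$, so the identity component of $L$ lies in $C$. Its orbits in $Y$ are open and have equal measure, so there are finitely many of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), it suffices to fix $S$ and consider geodesic submanifolds $Z$ covered by a translate $gX_S$. Let $\Lam$ be a finitely generated dense subgroup of $S$. Then only case (b) of Lemma~\ref{lem:types} occurs. The orbit $\Gam gS$ lies over $Z$, so $\Gam g\in\calE(\Lam)$. By Proposition~\ref{prop:finite}, $Z$ lies in one of $Z_{Y_1},\dots,Z_{Y_m}$. If $Z$ is maximal, it is one of them.

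For (2), the totally geodesic isometric embeddings of the universal cover of $\Sigma$ in $X$ form finitely many $G$-orbits. It suffices to consider the orbit of one embedding $\iota$, with image $X_S$. Let $\Lam$ be a finitely generated Zariski dense subgroup of $S$ that acts on $X_S$ by deck transformations of $\Sigma$. Suppose that $g\iota$ descends to a map from a finite cover of $\Sigma$ to $M$. Then $g\lam\in\Gam gC$ for all $\lam$ in a finite index subgroup of $\Lam$, because $C$ is the pointwise stabilizer of $X_S$. So $\Gam g\Lam$ lies in finitely many $C$-orbits, and $\Gam g\in Y_jC$ for some $j$. In case (b), the image of the immersion lies in $Z_{Y_j}$. In case (a), there are finitely many possibilities for $\Gam gC$, and hence for $\Gam g\iota$. Immersions with the same lift are commensurable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
The group $\Lam$ has a finitely generated Zariski dense subgroup $\Lam'$, and $\calE(\Lam)\subseteq\calE(\Lam')$. Here $S=G$ and $C$ is trivial, so $\calE(\Lam')$ is finite by Proposition~\ref{prop:finite} and Lemma~\ref{lem:types}. If $\Lam\le\Gam$ and $c\in\Comm_G(\Lam)$, then $\Gam c$ has finite $\Lam$-orbit. Thus $\Comm_G(\Lam)$ meets only finitely many cosets of $\Gam$.
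\end{proof}

\subsection{The proof of Theorem~\ref{thm:rich}}

After passing to a subsequence, $Z_i$ is covered by $g_iX_S$ for a fixed $S$, and $\Gam_i$ is the stabilizer of $g_iX_S$. Let $\Lam$ be a finitely generated dense subgroup of $S$, and let $Y_i=\Gam g_iL_i\in\calS$ be the closure of $\Gam g_iS$. It lies over $Z_i$, so Lemma~\ref{lem:types}(b) holds with $S'=S$. In particular, $\Gam\cap g_iL_ig_i^{-1}\le\Gam_i$.

By compactness of $\calS$, we may assume that $Y_i\to Y$. If $Y\ne\Gam\bs G$, then $Z_i\subseteq Z_Y$ for large $i$ by Theorem~\ref{thm:BQ}(3). This is impossible, since the $Z_i$ are maximal and distinct. So Lemma~\ref{lem:lift} applies and shows that $\bfH_0\ne\bfH$. As $\bfH$ is simple and $\rho$ is unbounded, $\rho$ extends. \qed

\begin{rem}
For semisimple $\bfH$, the same proof shows that a rich representation extends or is bounded on some simple factor. It need not extend on all factors. If $\rho'$ is a Zariski dense representation into a simple real group that does not extend, then $\gam\mapsto(\gam,\rho'(\gam))$ is Zariski dense, but its restriction to each $\Gam_i$ is not.
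\end{rem}

\subsection{Sharpness and a question}\label{ssec:final}

Theorem~\ref{thm:main} fails for a cyclic group generated by a loxodromic element of $D_G$. For every $\Gam$, the points lying over closed geodesics are dense in $\Gam\bs G$, and their orbits are not dense. For non-elementary groups, we have the following dichotomy.

\begin{prop}
Let $\Lam$ be non-elementary and suppose that $\calE(\Lam)$ is nonempty. If $\Gam$ is arithmetic, then $\calE(\Lam)$ is dense. If not, then $\calE(\Lam)$ is a closed null set.
\end{prop}

\begin{proof}
If $\Gam$ is nonarithmetic, the closure of $\calE(\Lam)$ is a proper closed invariant set. It is therefore contained in $\calE(\Lam)$, and it is null by ergodicity.

Now let $\Gam g\in\calE(\Lam)$ and $c\in\Comm_G(\Gam)$. The closure of $\Gam g\Lam$ is null. Transporting it through the two finite coverings of $\Gam\bs G$ by $(\Gam\cap c^{-1}\Gam c)\bs G$ shows that $\Gam cg\in\calE(\Lam)$. If $\Gam$ is arithmetic, such $c$ are dense in $G$.
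\end{proof}

Our arguments rely on compactness and give no bound on the number $m$ in Proposition~\ref{prop:finite}. The linear bound of Hu and Zhang \cite{HZ} covers complex submanifolds only, and we were not able to answer the following.

\begin{qtn}
Is the number of maximal totally real geodesic submanifolds of a nonarithmetic complex hyperbolic $n$-manifold bounded by its volume times a constant depending only on $n$?
\end{qtn}

\begin{thebibliography}{99}

\bibitem{BFMS1} U.~Bader, D.~Fisher, N.~Miller, and M.~Stover. Arithmeticity, superrigidity, and totally geodesic submanifolds. \emph{Ann. of Math.} 193 (2021), 837--861.

\bibitem{BFMS2} U.~Bader, D.~Fisher, N.~Miller, and M.~Stover. Arithmeticity, superrigidity and totally geodesic submanifolds of complex hyperbolic manifolds. \emph{Invent. Math.} 233 (2023), 169--222.

\bibitem{BF14} U.~Bader and A.~Furman. Boundaries, rigidity of representations, and Lyapunov exponents. In \emph{Proceedings of the ICM, Seoul 2014}; arXiv:1404.5107.

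\bibitem{BF22} U.~Bader and A.~Furman. An extension of Margulis's superrigidity theorem. In \emph{Dynamics, Geometry, Number Theory}, Univ. of Chicago Press, 2022, 47--65.

\bibitem{BMSU} G.~Baldi, N.~Miller, M.~Stover, and E.~Ullmo. Rich representations and superrigidity. arXiv:2402.03601.

\bibitem{BU} G.~Baldi and E.~Ullmo. Special subvarieties of non-arithmetic ball quotients and Hodge theory. \emph{Ann. of Math.} 197 (2023), 159--220.

\bibitem{BUr} G.~Baldi and D.~Urbanik. Effective atypical intersections and applications to orbit closures. arXiv:2406.16628.

\bibitem{Benoist} Y.~Benoist. Propri\'et\'es asymptotiques des groupes lin\'eaires (II). \emph{Adv. Stud. Pure Math.} 26 (2000), 33--48.

\bibitem{BL} Y.~Benoist and F.~Labourie. Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables. \emph{Invent. Math.} 111 (1993), 285--308.

\bibitem{BQ} Y.~Benoist and J.-F.~Quint. Stationary measures and invariant subsets of homogeneous spaces (III). \emph{Ann. of Math.} 178 (2013), 1017--1059.

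\bibitem{Brin} M.~Brin. Topological transitivity of one class of dynamical systems and flows of frames on manifolds of negative curvature. \emph{Funct. Anal. Appl.} 9 (1975).

\bibitem{BFMvL} N.~Brody, D.~Fisher, M.~Mj, and W.~van Limbeek. Greenberg--Shalom's commensurator hypothesis and applications. arXiv:2308.07785.

\bibitem{DK} F.~Dal'Bo and I.~Kim. A criterion of conjugacy for Zariski dense subgroups. \emph{C. R. Acad. Sci. Paris} 330 (2000).

\bibitem{DM} P.~Deligne and G.~D.~Mostow. Monodromy of hypergeometric functions and non-lattice integral monodromy. \emph{Publ. Math. IH\'ES} 63 (1986), 5--89.

\bibitem{ELO} S.~Edwards, M.~Lee, and H.~Oh. Anosov groups: local mixing, counting and equidistribution. \emph{Geom. Topol.} 27 (2023).

\bibitem{FFL} S.~Filip, D.~Fisher, and B.~Lowe. Finiteness of totally geodesic hypersurfaces. arXiv:2408.03430.

\bibitem{FMvL} D.~Fisher, M.~Mj, and W.~van Limbeek. Commensurators of normal subgroups of lattices. \emph{J. \'Ec. polytech. Math.} 11 (2024).

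\bibitem{GR} Y.~Guivarc'h and A.~Raugi. Actions of large semigroups and random walks on isometric extensions of boundaries. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 40 (2007), 209--249.

\bibitem{HZ} T.~Hu and R.~Zhang. Quantitative finiteness for maximal complex totally geodesic submanifolds of non-arithmetic ball quotients. arXiv:2611.03514.

\bibitem{KO} D.~M.~Kim and H.~Oh. Rigidity of Kleinian groups via self-joinings. \emph{Invent. Math.} 234 (2023).

\bibitem{KM} T.~Koberda and M.~Mj. Commensurators of thin normal subgroups and abelian quotients. arXiv:1907.04129.

\bibitem{MR} C.~Maclachlan and A.~W.~Reid. \emph{The Arithmetic of Hyperbolic 3-Manifolds}. Springer, 2003.

\bibitem{Margulis} G.~A.~Margulis. \emph{Discrete Subgroups of Semisimple Lie Groups}. Springer, 1991.

\bibitem{MM} G.~A.~Margulis and A.~Mohammadi. Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces. \emph{Ergodic Theory Dynam. Systems} 42 (2022).

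\bibitem{Miller} N.~Miller. Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds. arXiv:2610.23594.

\bibitem{Mj} M.~Mj. On discreteness of commensurators. \emph{Geom. Topol.} 15 (2011).

\bibitem{Prasad} G.~Prasad. $\R$-regular elements in Zariski-dense subgroups. \emph{Quart. J. Math. Oxford} 45 (1994), 541--545.

\bibitem{Vinberg} \`E.~B.~Vinberg. Rings of definition of dense subgroups of semisimple linear groups. \emph{Math. USSR Izv.} 5 (1971), 45--55.

\bibitem{Zimmer} R.~J.~Zimmer. \emph{Ergodic Theory and Semisimple Groups}. Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
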